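\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\Fs}{F^{\mathrm{sing}}}
\newcommand{\av}[1]{\langle#1\rangle}

\title[The Boltzmann--Nordheim Equation after Condensation]{On the Regularity of the Isotropic Boltzmann--Nordheim Equation after Condensation}
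\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Isotropic solutions of the Boltzmann--Nordheim equation for hard-sphere bosons can blow up and form a condensate in finite time, after which they are continued as measures. We prove that singularities form only at zero energy. For every conservative measure solution, the mass of the singular part on $(0,\infty)$ is nonincreasing. Every positive order of Besov regularity away from the origin propagates uniformly for $t\ge0$, with bounds that are polynomial in the inverse energy. In particular, every solution with smooth initial datum is, at all times, the sum of a Dirac mass at the origin and a density that is smooth at positive energies. This density solves the normal-fluid equation of the two-component model pointwise. The same results hold on finite time intervals for the isotropic four-wave kinetic equation. No smallness or entropy assumption is made. The proof adapts the two-stage entropy-free method of Luo and Liu: a small-energy estimate is combined with the geometry of the one-particle output maps and an absorption argument near a resonance set.
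\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Boltzmann--Nordheim equation describes a dilute gas of bosons \cite{Nordheim}. For a spatially homogeneous isotropic gas, its unknown is the occupation number $f(t,x)$ of the energy level $x\ge0$. The collision operator has a quadratic part, which is the classical Boltzmann operator, and a cubic part. The cubic part alone gives the four-wave kinetic equation associated with the cubic Schr\"odinger equation \cite{EVmem}. For both equations, bounded solutions may blow up and a Dirac mass may appear at $x=0$ in finite time; see \cite{EVinv,EVcmp,EVmem,Lu13}, and \cite{LL2} for recent work on condensation.

There are two descriptions of the gas after that time. The physics literature \cite{ST,LLPR,Spohn} postulates that the energy distribution is
\begin{equation}\label{eq:ansatz}
 F_t=f(t,x)\sqrt x\,dx+n(t)\delta_0,
\end{equation}
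where $f$ is continuous for $x>0$ and solves
\begin{equation}\label{eq:twofluid}
 \partial_tf=\mathcal C_4(f)+n(t)\,\mathcal C_3(f).
\end{equation}
The operator $\mathcal C_4$ accounts for collisions within the normal fluid, and $\mathcal C_3$ for collisions with the condensate. The mathematical theory, due to Lu \cite{Lu04,Lu05}, provides global solutions $F_t$ that are merely measures. It leaves open whether blow-up creates singularities at positive energies, or even singular measures there. Spohn pointed out that Lu's solutions were not known to solve the two-component system \cite[Appendix C]{Spohn}. The long-time theory likewise allows for a singular part on $(0,\infty)$ \cite{Lu05,CL}.

The regularity results known to us stop short of this regime. Lu \cite{Lu14} treats solutions for as long as their moment of order $-1/2$ is finite, which excludes a condensate. Escobedo, Mischler and Vel\'azquez \cite{EMV} construct local solutions behaving like $x^{-7/6}$, without the term $n\mathcal C_3$. Cai \cite{Cai} obtains regularity for interaction potentials that prevent condensation. Bandyopadhyay and Lukkarinen \cite{BL} prove smoothing for a linearization of $\mathcal C_3$.

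This paper settles the regularity question at positive energies for the full equation. Uniqueness is not assumed: the results apply to every conservative measure solution. We first show that the singular mass on $(0,\infty)$ cannot increase, so that the form \eqref{eq:ansatz} persists. We then show that Besov regularity of any positive order propagates away from the origin. For smooth data this gives
\[
 |\partial_x^kf(t,x)|\le C_k(1+x^{-N_k}),\qquad t\ge0,\quad x>0,\quad k\ge0,
\]
and \eqref{eq:twofluid} holds at every such $(t,x)$, including at the blow-up time.

Entropy is of no help here. The Bose entropy is sublinear and does not see the singular part of a measure. Moreover, the collision rate is unbounded near $x=0$, and finitely many collisions could carry a singularity from any small energy to energies of order one. Luo and Liu \cite{LL} met a related pair of difficulties for the Boltzmann equation with mass exchange, and replaced entropy by an argument in two stages. They first control the degenerate boundary of the state space. They then obtain uniform integrability from the one-particle output maps, by separating good collisions from those near a resonance set and closing with an absorption inequality. We follow that plan. Both stages need new estimates, because in our problem concentration at the boundary does occur.

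The starting point is an exact rewriting of the cubic operator. A particle of energy $x$ that meets partners of energies $a<b$ jumps to $x+(b-a)$ or to $x-(b-a)$ at the same nonnegative rate. Thus the output maps are translations, and the generator $\cL$ of the jumps is nonpositive on concave functions. This is a particle-by-particle form of the convexity property in \cite{Lu13,EVinv}; for $a=0$ it is the formula used in \cite{KV}. The first stage is the resulting bound
\[
 \int_t^{t+1}\!\!\int|\cL\theta|\,dF_\tau\,d\tau\le C\|\theta\|_\infty,\qquad \theta\ge0\text{ concave}.
\]
It allows a concave weight $\omega$ to be cut off below the energy $\delta$ at the cost $\omega(\delta)$, whatever happens near the origin.

In the second stage, the absence of new singular mass follows because translations preserve null sets. For a quantitative estimate one must deal with the resonance set $\{a=0,\ x=b\}$, on which the jump rate is discontinuous. Let $Z(\ell)$ be a weighted count of the collisions within distance about $\ell$ of this set. The dissipation due to a strictly concave weight yields
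\[
 Z(\ell)\le C\ell Z'(\ell)+C\delta^{1/4}.
\]
This is a hole-filling inequality in the sense of Widman \cite{Widman}, and it gives a small positive order of regularity. Higher orders follow from smoothing by the gain term, as in the classical theory \cite{Lions,MV}. Collisions with two very slow partners are kept out of the gain term and handled by commutator estimates in the manner of \cite{DL}.

Section~\ref{sec:model} states the main theorem, and Section~\ref{sec:jump} derives the jump form. The two stages are carried out in Section~\ref{sec:est}, which is the core of the paper. Section~\ref{sec:high} raises the regularity. Section~\ref{sec:classical} derives \eqref{eq:twofluid}, completes the proof, and gives an application to convergence to equilibrium.

\section{Model, assumptions, and main theorem}\label{sec:model}

\subsection{Collision operators}
Let $\beta=1$ for the Boltzmann--Nordheim equation and $\beta=0$ for the wave kinetic equation. Put
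\[
 x_*=y+z-x,\qquad W(x,y,z)=\bigl(\min\{x,y,z,x_*\}\bigr)_+^{1/2}.
\]
The operators in \eqref{eq:twofluid} are given by
\begin{align*}
 \sqrt x\,\mathcal C_4(f)(x)&=\iint W\Bigl[f(y)f(z)\bigl(\beta+f(x)+f(x_*)\bigr)-f(x)f(x_*)\bigl(\beta+f(y)+f(z)\bigr)\Bigr]dy\,dz,\\
 \sqrt x\,\mathcal C_3(f)(x)&=\int_0^x\Bigl[f(y)f(x-y)-f(x)\bigl(\beta+f(y)+f(x-y)\bigr)\Bigr]dy\\
 &\quad+2\int_0^\infty\Bigl[f(x+y)\bigl(\beta+f(x)+f(y)\bigr)-f(x)f(y)\Bigr]dy.
\end{align*}

\subsection{Assumptions on the initial datum}
The datum is a nonnegative Borel measure on $[0,\infty)$ with
\[
 \textnormal{(IC1)}\qquad 0<M:=\int dF_0<\infty,\qquad E:=\int x\,dF_0<\infty.
\]
Measures are extended by zero to $\R$, and absolutely continuous measures are identified with their densities. We write $\Fs$ for the Lebesgue-singular part of the restriction of $F$ to $(0,\infty)$.

Fix a smooth nondecreasing $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$, and set $\zeta_r(x)=\zeta(x/r)$. Let $(P_j)_{j\ge0}$ be an even Littlewood--Paley decomposition on $\R$, with $P_0$ supported in $|\xi|\le2$ and $P_j$ in $2^{j-1}\le|\xi|\le2^{j+1}$. The norm of $B^s_{1,\infty}(\R)$ is
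\[
 \|g\|_s=\sup_{j\ge0}2^{js}\|P_jg\|_{L^1}.
\]
We use Bernstein's inequalities and the usual embeddings freely \cite[Chapter 2]{BCD}. The regularity assumption of order $s_*>0$ is that, for some $C$ and $N$,
\[
 \textnormal{(IC2)}\qquad \|\zeta_rF_0\|_{s_*}\le Cr^{-N},\qquad 0<r\le1.
\]
Smoothness is expressed by
\[
 \textnormal{(IC3)}\qquad\text{(IC2) holds for every }s_*>0,\text{ with }C,N\text{ depending on }s_*.
\]
For instance, $F_0=f_0\sqrt x\,dx+n_0\delta_0$ satisfies (IC3) if $n_0\ge0$ and $f_0$ is the product of a nonnegative Schwartz function and $x^{-\gamma}$, $\gamma<3/2$.

\subsection{Weak solutions}
For $\varphi\in C_b^2([0,\infty))$ define
\[
 \mathcal K[\varphi]=\frac{W(x,y,z)}{\sqrt{xyz}}\bigl(\varphi(x)+\varphi(x_*)-\varphi(y)-\varphi(z)\bigr),\qquad
 \mathcal J[\varphi]=\frac12\int_0^{y+z}\mathcal K[\varphi]\sqrt x\,dx.
\]
Both functions extend continuously to zero energies, $\mathcal K[\varphi]$ is bounded, and $|\mathcal J[\varphi]|\le C(1+\sqrt y+\sqrt z)$; see \cite[Remark 1.3]{CL}.

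\begin{definition}\label{def:weak}
A conservative weak solution is a family $(F_t)_{t\ge0}$ of nonnegative Borel measures on $[0,\infty)$, with mass $M$ and energy $E$, such that for every $\varphi\in C_b^2([0,\infty))$ the function $t\mapsto\int\varphi\,dF_t$ is $C^1$ and
\begin{equation}\label{eq:weak}
 \frac d{dt}\int\varphi\,dF_t=\int\mathcal K[\varphi]\,dF_t^{\otimes3}+\beta\int\mathcal J[\varphi]\,dF_t^{\otimes2}.
\end{equation}
\end{definition}

For $\beta=1$ this is \cite[Definition 1.2]{CL}, and a solution exists for every datum satisfying (IC1) \cite{Lu04}. For $\beta=0$ these are the finite-energy solutions with interacting condensate of \cite{EVmem}.

Throughout, $I=[0,\infty)$ if $\beta=1$, and $I=[0,T]$ with $T<\infty$ arbitrary if $\beta=0$. Constants may depend on $M$, $E$, the constants in (IC2), the regularity indices, and on $T$ if $\beta=0$. They do not depend on $t\in I$ or on the choice of solution.

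\begin{theorem}[Structure and regularity at positive energies]\label{thm:main}
Assume \textnormal{(IC1)}, and let $(F_t)$ be any conservative weak solution with datum $F_0$. Then
\begin{equation}\label{eq:main-sing}
 t\mapsto\int d\Fs_t\quad\text{and}\quad t\mapsto\int x\,d\Fs_t\quad\text{are nonincreasing}.
\end{equation}
In particular, if $\Fs_0=0$, then $F_t$ has the form \eqref{eq:ansatz} for every $t\ge0$.

Under \textnormal{(IC2)}, there are $C$ and $N$ such that
\begin{equation}\label{eq:main-besov}
 \sup_{t\in I}\|\zeta_rF_t\|_{s_*}\le Cr^{-N},\qquad0<r\le1.
\end{equation}
If $s_*>2$, then $f\in C^1([0,\infty)\times(0,\infty))$, the integrals defining $\mathcal C_4(f)$ and $\mathcal C_3(f)$ converge absolutely, and \eqref{eq:twofluid} holds for all $t\ge0$ and $x>0$, with
\[
 n(t)=M-\int_0^\infty f(t,x)\sqrt x\,dx.
\]
Under \textnormal{(IC3)}, $f(t,\cdot)\in C^\infty(0,\infty)$ and, for every $k\ge0$,
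\begin{equation}\label{eq:main-smooth}
 \sup_{t\in I}|\partial_x^kf(t,x)|\le C_k(1+x^{-N_k}),\qquad x>0.
\end{equation}
\end{theorem}

\begin{remark}[Scope of the theorem]\normalfont
Some growth at $x=0$ is necessary in \eqref{eq:main-smooth}, since solutions blow up, but our exponents are not optimal. The theorem does not address uniqueness or the precise behavior of $f$ at the origin. In particular, $n(t)$ is determined here by conservation of mass. We do not derive the differential equation for $n(t)$ in terms of $\lim_{x\to0}xf(t,x)$ proposed in \cite{Spohn}.
\end{remark}

\section{The equation in jump form}\label{sec:jump}

Write $\Delta_h\varphi(x)=\varphi(x+h)+\varphi(x-h)-2\varphi(x)$, and set
\[
 \Theta(\xi)=\begin{cases}\frac12(1+\xi)_+^{1/2},&\xi\le0,\\[2pt] 1-\frac12(1-\xi)_+^{1/2},&\xi\ge0.\end{cases}
\]
For $0\le a\le b$ we always put $h=b-a$, and we define
\[
 k_{a,b}(x)=\Theta\Bigl(\frac{x-b}a\Bigr)\quad(a>0),\qquad k_{0,b}(x)=\one_{\{x>b\}}+\tfrac12\one_{\{x=b\}}.
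\]
The function $k_{a,b}$ is nondecreasing. It vanishes for $x<h$, equals $1/2$ at $x=b$, and equals $1$ for $x>a+b$. Furthermore,
\begin{equation}\label{eq:k}
 |k_{a,b}(x)-k_{a,b}(y)|\le\sqrt{|x-y|/a}\quad(a>0),\qquad k_{a,b}(x)\le\sqrt{2x/b}\quad(x,b>0).
\end{equation}
For the second bound, note that if $x<b/2$ and $k_{a,b}(x)\ne0$, then $a>b/2$ and $k_{a,b}(x)\le\frac12\sqrt{x/a}$.

The partner measure and the generator are
\[
 \Pi_t(da,db)=\frac2{\sqrt b}\one_{\{a<b\}}F_t(da)F_t(db),\qquad
 \cL_t\varphi(x)=\frac1{\sqrt x}\int k_{a,b}(x)\Delta_h\varphi(x)\,d\Pi_t,
\]
where $x^{-1/2}k_{a,b}(x)$ is taken to be zero at $x=0$. The time index is often omitted. Since $h\le\min\{x,b\}$ whenever $k_{a,b}(x)\ne0$,
\begin{equation}\label{eq:rates}
 |\cL\varphi|\le2M^2\operatorname{Lip}\varphi,\qquad\int_{b\le\eta}h\,d\Pi\le M^2\sqrt\eta,\qquad\Pi(b\ge\eta)\le M^2/\sqrt\eta.
\end{equation}
The quadratic gain and the collision frequency are
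\[
 G(x)=\iint\frac{W(x,y,z)}{\sqrt{yz}}F(dy)F(dz),\qquad
 \nu(x)=\int\frac{\max\{x,y\}+\frac13\min\{x,y\}}{\sqrt{\max\{x,y\}}}F(dy),
\]
with the limiting values of the quotients at zero energies.

\begin{lemma}[Jump representation]\label{lem:jump}
For every bounded Lipschitz $\varphi$, in the time-integrated sense,
\begin{equation}\label{eq:jump}
 \frac d{dt}\int\varphi\,dF=\int\cL\varphi\,dF+\beta\int\varphi G\,dx-\beta\int\nu\varphi\,dF.
\end{equation}
Moreover, $\int G\,dx=\int\nu\,dF\le C$, and for $x>0$,
\begin{equation}\label{eq:nu}
 M\sqrt x\le\nu\le C(1+\sqrt x),\qquad 0\le\nu'\le\frac M{\sqrt x},\qquad \nu''=-\frac1{4x^{5/2}}\int(x-y)_+F(dy).
\end{equation}
\end{lemma}

\begin{proof}
Step 1: three positive energies. Let $\varphi\in C_b^2$, and let $\mathcal K^{\rm sym}$ be the average of $\mathcal K[\varphi]$ over the permutations of its arguments. Collecting terms gives
\begin{equation}\label{eq:sym}
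 3\sqrt{xyz}\,\mathcal K^{\rm sym}=\sum_{\rm cyc}\bigl[W(x,y,z)\varphi(y+z-x)-2\kappa(x;y,z)\varphi(x)\bigr],
\end{equation}
where
\begin{equation}\label{eq:kappa}
 2\kappa(x;y,z)=W(y,x,z)+W(z,x,y)-W(x,y,z).
\end{equation}
Order the three energies as $a\le b\le c$, and put $e=(a+b-c)_+$. Then $W(a,b,c)=W(b,a,c)=\sqrt a$ and $W(c,a,b)=\sqrt e$. Hence
\[
 \kappa(a;b,c)=\kappa(b;a,c)=\tfrac12\sqrt e,\qquad\kappa(c;a,b)=\sqrt a-\tfrac12\sqrt e.
\]
In all three cases, $\kappa(x;y,z)=\sqrt y\,k_{y,z}(x)\ge0$ for $y\le z$. In the sum $\sum_{\rm cyc}\kappa(x;y,z)\Delta_{|y-z|}\varphi(x)$, the coefficients of $\varphi(b+c-a)$, $\varphi(a+c-b)$ and $\varphi(e)$ are therefore $\sqrt a$, $\sqrt a$ and $\sqrt e$. Comparison with \eqref{eq:sym} gives
\begin{equation}\label{eq:sym2}
 3\mathcal K^{\rm sym}=\sum_{\rm cyc}\frac{\kappa(x;y,z)}{\sqrt{xyz}}\Delta_{|y-z|}\varphi(x).
\end{equation}

Step 2: zero energies. Let $a\downarrow0$ with $0<b\le c$ fixed. The term of \eqref{eq:sym2} in which $a$ jumps vanishes for small $a$. The other two converge to the corresponding terms with $k_{0,b}(c)$ and $k_{0,c}(b)$, whose sum is $\Delta_b\varphi(c)/\sqrt{bc}$. This tends to zero as $b\downarrow0$, so triples with two zero energies do not contribute. Integrating \eqref{eq:sym2} yields $\int\mathcal K[\varphi]\,dF^{\otimes3}=\int\cL\varphi\,dF$.

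Step 3: the quadratic term and Lipschitz tests. The kernel $W$ is invariant under $x\mapsto x_*$, and $\int W\,dx=\sqrt y\,(z+y/3)$ for $y\le z$. This gives the last two terms of \eqref{eq:jump}, and also $\int G=\int\nu\,dF$. The relations \eqref{eq:nu} follow from the formula for $\nu$ and its derivatives. Finally, mollification, \eqref{eq:rates} and dominated convergence extend \eqref{eq:jump} to bounded Lipschitz tests.
\end{proof}

For $\psi\in C_c^\infty(0,1)$ and $\ell>0$, put $\psi_\ell=\ell^{-1}\psi(\cdot/\ell)$ and
\[
 w=\psi_\ell*F,\qquad w_{a,b}=\psi_\ell*\bigl(x^{-1/2}k_{a,b}F\bigr).
\]
Note that $w_{a,b}$ is supported in $[h,\infty)$. By \eqref{eq:jump}, $w(t,x)$ is Lipschitz in $t$ for each $x$, and
\begin{equation}\label{eq:w}
 \partial_tw=\int\Delta_hw_{a,b}\,d\Pi+\beta\,\psi_\ell*(G-\nu F).
\end{equation}

\section{Regularity estimates without entropy}\label{sec:est}

Fix a nonnegative $\rho\in C_c^\infty(0,1/2)$ with integral one.

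\subsection{The small-energy estimates}
Small energies enter in two ways: a slow particle may jump upward, and two slow partners may move a fast particle. We estimate these effects in turn.

\begin{lemma}[Flux bound]\label{lem:flux}
Let $\theta\ge0$ be bounded, concave and Lipschitz on $[0,\infty)$. Then $\cL\theta\le0$, and
\[
 \int_{t_1}^{t_2}\!\!\int|\cL\theta|\,dF\,dt\le C(1+t_2-t_1)\|\theta\|_\infty,\qquad 0\le t_1\le t_2.
\]
\end{lemma}

\begin{proof}
Concavity gives $\Delta_h\theta(x)\le0$ for $h\le x$. By \eqref{eq:jump}, the left-hand side is at most $\int\theta\,dF_{t_1}+\int_{t_1}^{t_2}\int\theta G\,dx\,dt$.
\end{proof}

\begin{lemma}[Slow partners]\label{lem:slow}
Let $\varphi\ge0$ be Lipschitz and vanish on $(-\infty,\delta]$, and let $0<\ell,\eta\le\delta/8$. Let $\Phi$ be convex and $1$-Lipschitz with $\Phi(0)=0$, and let $\Phi'$ be any choice of its subgradient. Then
\[
 \int_{b<\eta}\int\varphi\,\Phi'(w)\,\Delta_hw_{a,b}\,dx\,d\Pi\le C_\psi M^3\sqrt{\eta/\delta}\,\operatorname{Lip}\varphi.
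\]
\end{lemma}

\begin{proof}
If $x\ge\delta$ and $b<\eta$, then $\Delta_hw_{a,b}(x)$ involves only energies $y$ with $|x-y|\le\delta/4$, and there $k_{a,b}(y)=1$. Thus $\Delta_hw_{a,b}=x^{-1/2}\Delta_hw+e_h$, where
\[
 e_h(x)=\int\bigl(y^{-1/2}-x^{-1/2}\bigr)\Delta_h\psi_\ell(x-y)\,F(dy).
\]
Treating $h\le\ell$ and $h>\ell$ separately shows that $\int|z||\Delta_h\psi_\ell(z)|\,dz\le C_\psi h$. As $\varphi(x)\le x\operatorname{Lip}\varphi$,
\[
 \int\varphi|e_h|\,dx\le C_\psi Mh\sup_x\bigl(x^{-3/2}\varphi\bigr)\le C_\psi Mh\,\delta^{-1/2}\operatorname{Lip}\varphi.
\]
By convexity, $\Phi'(w)\Delta_hw\le\Delta_h\Phi(w)$. The remaining term is therefore at most
\[
 \int\Phi(w)\,\Delta_h(x^{-1/2}\varphi)\,dx\le2h\operatorname{Lip}(x^{-1/2}\varphi)\|w\|_{L^1}\le C_\psi Mh\,\delta^{-1/2}\operatorname{Lip}\varphi.
\]
Now integrate in $\Pi$ and use \eqref{eq:rates}.
\end{proof}

\subsection{Output maps and the singular part}

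\begin{proposition}[No creation of singular mass]\label{prop:sing}
Under \textnormal{(IC1)}, the function $t\mapsto\int\min\{x,R\}\,d\Fs_t$ is nonincreasing for every $R>0$.
\end{proposition}

\begin{proof}
Step 1: decomposition of the gain. Let $g_t=\liminf_{j\to\infty}\rho_{1/j}*F_t$. This is a jointly measurable density for the absolutely continuous part of $F_t$. Fix $\delta>0$ and $0<\eta\le\delta/8$. For a finite measure $\mu\ge0$ define $\mathcal G\mu$ and $\lambda$ by
\begin{align*}
 \int\phi\,d\mathcal G\mu&=\int_{b\ge\eta}\int x^{-1/2}k_{a,b}(x)\bigl[\phi(x+h)+\phi(x-h)\bigr]\mu(dx)\,d\Pi,\\
 \lambda(x)&=2x^{-1/2}\int_{b\ge\eta}k_{a,b}(x)\,d\Pi.
\end{align*}
By \eqref{eq:k}, $\lambda\le3M^2/\eta$. The output maps $x\mapsto x\pm h$ preserve null sets, so $\mathcal Gg$ is absolutely continuous even if the partners are singular. Thus $S_t=\mathcal Gg_t+\beta G_t$ is bounded in $L^1$ uniformly in $t$, and for each $t$,
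\[
 U(q,t):=\sup_{|A|\le q}\int_AS_t\,dx\longrightarrow0\qquad\text{as }q\downarrow0.
\]

Step 2: the singular part is a subsolution. Take $\psi=\rho$ in \eqref{eq:w}. Dropping nonpositive terms,
\[
 \partial_tw\le\int_{b<\eta}\Delta_hw_{a,b}\,d\Pi+\rho_\ell*\bigl(S+\mathcal G\Fs-\lambda\Fs\bigr).
\]
Let $\varphi\ge0$ be Lipschitz with compact support in $[\delta,\infty)$, let $K>0$, and multiply by $\varphi\one_{\{w>K\}}$. The set $\{w>K\}$ has measure at most $M/K$, and $\rho_\ell*\Fs\le K$ outside it. For $\ell\le\delta/8$, Lemma~\ref{lem:slow} gives
\begin{align*}
 \frac d{dt}\int\varphi(w-K)_+dx&\le C_{\varphi,\delta}\sqrt\eta+\|\varphi\|_\infty U(M/K,t)+\int\varphi\,\rho_\ell*(\mathcal G\Fs-\lambda\Fs)\,dx\\
 &\quad+\frac{3M^2}\eta\int\varphi\min\{K,\rho_\ell*\Fs\}\,dx.
\end{align*}
As $\ell\downarrow0$, we have $\rho_\ell*\Fs\to0$ and $w\to g$ almost everywhere. The last term thus tends to zero. Since $(w-K)_+=w-\min\{w,K\}$,
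\[
 \int\varphi(w-K)_+dx\longrightarrow\int\varphi\,d\Fs+\int\varphi(g-K)_+dx.
\]
Integrate in time, and let $\ell\downarrow0$, $K\to\infty$ and $\eta\downarrow0$ in this order. Dominated convergence yields
\begin{equation}\label{eq:subsol}
 \int\varphi\,d\Fs_{t_2}\le\int\varphi\,d\Fs_{t_1}+\int_{t_1}^{t_2}\!\!\int\cL\varphi\,d\Fs\,dt.
\end{equation}
By \eqref{eq:rates}, this extends to all bounded Lipschitz $\varphi\ge0$ that vanish on $[0,\delta]$.

Step 3: removal of the cutoff. For $\delta<R$, take $\theta=\min\{x,\delta\}$ and $\varphi=\min\{x,R\}-\theta$. Then $\cL\varphi\le|\cL\theta|$. Since $\Fs\le F$, Lemma~\ref{lem:flux} bounds the last term of \eqref{eq:subsol} by $C(1+t_2-t_1)\delta$. Let $\delta\downarrow0$.
\end{proof}

\subsection{The resonance bootstrap}
Uniformity in time comes from the damping $\beta\nu\ge\beta M\sqrt x$. Let $t\in I$ and $0<\delta\le1$. If $A\ge0$ has integral at most $A_0$ over every subinterval of $I$ of length at most one, then
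\begin{equation}\label{eq:average}
 \av A:=\int_0^te^{-\beta M\sqrt\delta\,(t-\tau)}A(\tau)\,d\tau\le C\delta^{-1/2}A_0.
\end{equation}
When $\beta=0$, this holds because $t\le T$.

\begin{proposition}[A positive order of regularity]\label{prop:first}
Under \textnormal{(IC1)} and \textnormal{(IC2)}, there is $s_0\in(0,s_*]$ such that
\[
 \sup_{t\in I}\|\zeta_rF_t\|_{s_0}\le C/r,\qquad0<r\le1.
\]
\end{proposition}

\begin{proof}
Take $\psi=\rho-\rho_2$, so that $\psi_\ell=\rho_\ell-\rho_{2\ell}$, $\int\psi=0$ and $0<\|\psi\|_{L^1}\le2$. Fix $t\in I$, and let
\[
 0<\delta\le\tfrac18,\qquad\eta=\delta^3,\qquad0<\ell\le\delta^p,
\]
with $p\ge3$ chosen in Step 1. For $x\ge0$ put
\[
 \omega=x^{3/4},\qquad\theta=\min\{x,\delta\}^{3/4},\qquad\varphi=\omega-\theta,\qquad X(t)=\int\varphi\,|w(t,x)|\,dx.
\]
We derive a balance for $X$, compare its defect with its dissipation, and absorb the former.

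Step 1: the initial value. Let $s'=\min\{s_*,1/2\}$. As $\int\psi=0$, (IC2) gives $\int_\delta^\infty|w(0,x)|\,dx\le C\ell^{s'}\delta^{-N}$. Also $\int x|w|\,dx\le C$. By H\"older's inequality, a sufficiently large $p$, independent of $\delta$, ensures that
\[
 X(0)\le C(\ell^{s'}\delta^{-N})^{1/4}\le C\delta^{1/4}.
\]

Step 2: the balance. Let $\chi=1$ where $w\ge0$ and $\chi=-1$ elsewhere. We multiply \eqref{eq:w} by $\varphi\chi$.

For $y\le z$, the function $W(\cdot,y,z)/\sqrt{yz}$ is supported in $[0,2z]$ and has total variation at most $2/\sqrt z$. Hence
\[
 \int\varphi|\psi_\ell*G|\,dx\le C\ell M\int z^{1/4}F(dz)\le C\ell.
\]
By \eqref{eq:nu}, replacing $\psi_\ell*(\nu F)$ by $\nu w$ also costs at most $C\ell$. This leaves the damping term $\beta\nu|w|\ge\beta M\sqrt\delta|w|$ on $x\ge\delta$. By Lemma~\ref{lem:slow}, partners with $b<\eta$ contribute at most $C\delta^{-1/4}\sqrt{\eta/\delta}=C\delta^{3/4}$.

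For $b\ge\eta$ we use
\begin{equation}\label{eq:kato}
 \chi\Delta_hw_{a,b}\le\Delta_h|w_{a,b}|+2\bigl(|w_{a,b}|-\chi w_{a,b}\bigr).
\end{equation}
All the resulting integrals converge by \eqref{eq:k} and \eqref{eq:rates}. In the first term, move $\Delta_h$ onto $\varphi$. On $x\ge h$ we have $\Delta_h\varphi=-|\Delta_h\omega|+|\Delta_h\theta|$, and
\[
 \iint|w_{a,b}||\Delta_h\theta|\,dx\,d\Pi\le\int|\cL\widetilde\theta|\,dF,\qquad\widetilde\theta(y)=\int|\psi_\ell(z)|\,\theta(y+z)\,dz.
\]
The function $\widetilde\theta$ is concave, Lipschitz and bounded by $2\delta^{3/4}$, so Lemma~\ref{lem:flux} applies. In the second term of \eqref{eq:kato}, replace $w_{a,b}$ by $x^{-1/2}v_{a,b}$, where $v_{a,b}=\psi_\ell*(k_{a,b}F)$. The cost is at most $C\ell\delta^{-3/4}\eta^{-1/2}\le C\delta^{3/4}$. Integrating in time with the weight in \eqref{eq:average}, we find
\begin{equation}\label{eq:balance}
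 X(t)+\av{\mathcal D}\le\av{\mathcal E}+C\delta^{1/4},
\end{equation}
where
\[
 \mathcal D=\int_{b\ge\eta}\int_h^\infty|w_{a,b}||\Delta_h\omega|\,dx\,d\Pi,\qquad
 \mathcal E=2\int_{b\ge\eta}\int_\delta^\infty x^{1/4}\bigl(|v_{a,b}|-\chi v_{a,b}\bigr)dx\,d\Pi.
\]

Step 3: the defect. Measure the distance to the resonance set by $q=\max\{a,|y-b|\}$, and introduce
\begin{gather*}
 \cR(da,db,dy)=b^{-1/4}\zeta_{\delta/8}(b)\,F(da)F(db)F(dy),\\
 \cN(\ell)=\cR(q\le\ell),\qquad\cH(\ell)=\int_{q>\ell}\sqrt{\ell/q}\,d\cR.
\end{gather*}
We claim that, for $0<\eps<1$,
\begin{equation}\label{eq:defect}
 \mathcal E\le C\eps\,\cN(\eps\ell)+C_\eps\cH(\eps\ell),
\end{equation}
with $C$ independent of $\eps$. For any $\lambda\ge0$, possibly depending on $x,a,b$,
\[
 |v_{a,b}|-\chi v_{a,b}\le2|v_{a,b}-\lambda w|=2\Bigl|\int\psi_\ell(x-y)\bigl(k_{a,b}(y)-\lambda\bigr)F(dy)\Bigr|.
\]
In particular, the integrand of $\mathcal E$ vanishes if $k_{a,b}$ is constant on $[x-\ell,x]$. We may thus assume $|x-b|\le a+\ell$. Since $x\ge\delta$, this implies $b\ge\delta/4$ and $x\le3b$. Consequently $x^{1/4}\,d\Pi\,F(dy)\le C\,d\cR$.

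If $a>\ell$, choose $\lambda=k_{a,b}(x)$. The relevant $y$ satisfy $a\le q\le3a$, and \eqref{eq:k} gives $|k_{a,b}(y)-\lambda|\le\sqrt{3\ell/q}$. These collisions contribute at most $C\cH(\ell)$.

If $a\le\ell$, the relevant $y$ satisfy $q\le3\ell$. Let $B=\{y:q\le\eps\ell\}$, which is empty for $a>\eps\ell$. Choose $\lambda\in[0,1]$ with $\int_B(k_{a,b}-\lambda)\,dF=0$. In the integral over $B$ we can then subtract $\psi_\ell(x-b)$ from $\psi_\ell(x-y)$, and
\begin{equation}\label{eq:shift}
 \|\psi_\ell(\cdot-y)-\psi_\ell(\cdot-b)\|_{L^1}\le\eps\|\psi'\|_{L^1},\qquad y\in B.
\end{equation}
These collisions contribute at most $C\eps\cN(\eps\ell)+C\cR(\eps\ell<q\le3\ell)$. Both $\cH(\ell)$ and $\cR(\eps\ell<q\le3\ell)$ are bounded by $\sqrt{3/\eps}\,\cH(\eps\ell)$, and \eqref{eq:defect} follows.

Step 4: the dissipation. Insert the factor $\zeta_{\delta/8}(b)$ in $\mathcal D$, and keep only $a\le\eps\ell$ and $b\le x\le b+\ell$. There $x/2\le h\le x$, so $|\Delta_h\omega(x)|\ge cb^{3/4}$. By \eqref{eq:shift},
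\[
 \int_b^{b+\ell}|w_{a,b}|\,dx\ge\bigl(\|\psi\|_{L^1}-\eps\|\psi'\|_{L^1}\bigr)\int_B\frac{k_{a,b}(y)}{\sqrt y}F(dy)-2\int_{\eps\ell<q\le\ell}\frac{F(dy)}{\sqrt y}.
\]
Here $b/2\le y\le2b$, and $k_{a,b}(y)\ge1/2$ for $y\ge b$. For all small $\eps$ we obtain, with $c>0$ independent of $\eps$,
\[
 \mathcal D\ge c\,\cR(q\le\eps\ell,\ y\ge b)-C_\eps\cH(\eps\ell).
\]
The weight in $\cR$ has Lipschitz constant at most $C\delta^{-5/4}$, and $q$ is symmetric in $b$ and $y$. Exchanging these two variables gives
\[
 \cR(q\le\eps\ell,\ y\ge b)\ge\tfrac12\cN(\eps\ell)-C\ell\delta^{-5/4}.
\]
Fix $\eps$, independently of $\delta$ and $\ell$, so that the first term of \eqref{eq:defect} is absorbed. Then \eqref{eq:balance} becomes
\begin{equation}\label{eq:absorb}
 X(t)+c\av{\cN(\eps\ell)}\le C\av{\cH(\eps\ell)}+C\delta^{1/4},\qquad0<\ell\le\delta^p.
\end{equation}

Step 5: absorption across scales. With $t$ and $\delta$ fixed, set
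\[
 Z(\ell)=\av{\cN(\ell)+\cH(\ell)}=\Bigl\langle\int\min\bigl\{1,\sqrt{\ell/q}\bigr\}\,d\cR\Bigr\rangle.
\]
This function is locally Lipschitz on $(0,\infty)$. It satisfies $Z\le C\delta^{-3/4}$ and $\ell Z'(\ell)=\frac12\av{\cH(\ell)}$ almost everywhere. By \eqref{eq:absorb},
\[
 Z(\ell)\le C_1\ell Z'(\ell)+C_2\delta^{1/4}\qquad\text{for a.e. }\ell\le\eps\delta^p.
\]
Hence $\ell^{-1/C_1}(Z(\ell)-C_2\delta^{1/4})$ is nondecreasing on this range. For $\ell=\delta^{p+C_1}$ we deduce
\[
 Z(\eps\ell)\le C_2\delta^{1/4}+\delta Z(\eps\delta^p)\le C\delta^{1/4}.
\]
Returning to \eqref{eq:absorb} gives $X(t)\le C\delta^{1/4}$. Since $\omega\le\varphi+\delta^{3/4}$, we have shown that
\begin{equation}\label{eq:power}
 \int x^{3/4}|\psi_\ell*F_t|\,dx\le C\ell^\alpha,\qquad\alpha=\frac1{4(p+C_1)},
\end{equation}
for small $\ell$. After enlarging $C$, this holds for all $\ell\le1$.

Step 6: the Besov bound. In the sense of distributions, $F-\rho_\ell*F=\sum_{i\ge1}\psi_{2^{-i}\ell}*F$. Thus \eqref{eq:power} gives $\|\zeta_r(F-\rho_\ell*F)\|_{L^1}\le Cr^{-3/4}\ell^\alpha$. On the other hand, $\|\zeta_r(\rho_\ell*F)\|_{W^{1,1}}\le C/(r\ell)$. Therefore
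\[
 \|P_j(\zeta_rF)\|_{L^1}\le Cr^{-1}\bigl(\ell^\alpha+2^{-j}/\ell\bigr).
\]
Take $\ell=2^{-j/2}$ and $s_0=\min\{\alpha/2,s_*\}$.
\end{proof}

\section{Propagation of higher regularity}\label{sec:high}

For $s>0$, let $(H_s)$ denote the following statement: for some $C$ and $N$,
\[
 \sup_{t\in I}\|\zeta_rF_t\|_s\le Cr^{-N},\qquad0<r\le1.
\]
In this section $\sigma=\frac12\min\{s,1\}$.

\subsection{Commutator estimates}
For a continuous function $L$ of at most polynomial growth, put
\[
 [L]_s=\|P_0L'\|_\infty+\sup_{i\ge1}2^{is}\|P_iL'\|_{L^1}.
\]
This seminorm is bounded by $C\|L'\|_s$, and also by $C(\|L'\|_\infty+\|L''\|_s)$. The next lemma is a standard paraproduct computation, which we include in the form needed.

\begin{lemma}[Multipliers]\label{lem:comm}
For $s>0$, $j\ge0$ and an integer $k>s+2$,
\begin{align}
 \|[P_j,L]g\|_{L^1}&\le C2^{-j(s+\sigma)}[L]_s\|g\|_s,\label{eq:comm1}\\
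 \|Lg\|_s&\le C\bigl(\|L\|_\infty+[L]_s\bigr)\|g\|_s,\label{eq:prod}\\
 \|\partial_x[P_j,L]g\|_{L^1}&\le C2^{-js}\|L\|_{C_b^k}\|g\|_s.\label{eq:comm2}
\end{align}
\end{lemma}

\begin{proof}
Normalize $\|g\|_s=1$. Write $L=L^-+L^+$, with $L^+=\sum_{i\ge\max\{1,j-4\}}P_iL$. In $[P_j,L^-]g$, only the pieces $P_ig$ with $|i-j|\le6$ contribute. If $p_j$ is the kernel of $P_j$, this commutator has kernel $p_j(x-y)(L^-(y)-L^-(x))$. Hence
\[
 2^j\|[P_j,L^-]g\|_{L^1}+\|\partial_x[P_j,L^-]g\|_{L^1}\le C2^{-js}\|(L^-)'\|_\infty.
\]
Suppose that $[L]_s\le1$. Bernstein's inequalities give $\|P_iL\|_{L^p}\le C2^{-i(s+1/p)}$ for $i\ge1$ and $1\le p\le\infty$. They also give $\|(L^-)'\|_\infty\le C2^{j(1-\sigma)}$ and $\|g\|_{L^{1/(1-\sigma)}}\le C$. Thus
\[
 \|L^+P_jg\|_{L^1}\le C2^{-2js},\qquad\|L^+g\|_{L^1}\le\|L^+\|_{L^{1/\sigma}}\|g\|_{L^{1/(1-\sigma)}}\le C2^{-j(s+\sigma)}.
\]
This proves \eqref{eq:comm1}, which implies \eqref{eq:prod}. If instead $\|L\|_{C_b^k}\le1$, then $\|(L^-)'\|_\infty\le C$ and $\|L^+\|_{C_b^1}\le C2^{-j(s+1)}$, and \eqref{eq:comm2} follows.
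\end{proof}

\subsection{Smoothing by collisions}
Let $0<\eta\le1$. We write $A\lesssim B$ if $A\le C\eta^{-N}B$, where $C$ and $N$ are independent of $t$, $\eta$, the cutoff radius $r$, and the frequency indices. A function $A$ on $\R$ is called
\[
 \text{a \emph{rate} if }\ \|A\|_\infty+\|A'\|_s\lesssim1,\qquad\text{a \emph{source} if }\ \|A\|_{s+\sigma}\lesssim1.
\]
Products of rates are rates by \eqref{eq:prod}, and a rate with $L^1$ norm $\lesssim1$ is a source. Suppose that $\|u\|_s\lesssim1$, and put $\check u(x)=u(-x)$. Then $V*u$ is a rate whenever the supremum norm and total variation of $V$ are $\lesssim1$. Moreover, $u*u$ and $u*\check u$ are sources, since their norms $\|\cdot\|_{2s}$ are at most $C\|u\|_s^2$.

\begin{lemma}[Collisions of regular particles]\label{lem:regular}
Let $g_1,g_2,g_3$ be supported in $[\eta/2,\infty)$ with $\|g_l\|_s\lesssim1$, and put $u_l=x^{-1/2}g_l$. On $[\eta/2,\infty)$, the function
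\begin{equation}\label{eq:T}
 \iint W(x,y,z)u_1(y)u_2(z)u_3(y+z-x)\,dy\,dz
\end{equation}
coincides with a source, and the functions
\begin{equation}\label{eq:A}
 \iint W(x,y,z)u_1(y)u_2(z)\,dy\,dz,\qquad\iint W(y,x,z)u_1(y)u_2(z)\,dy\,dz
\end{equation}
coincide with rates.
\end{lemma}

\begin{proof}
Set $\phi=\zeta_{\eta/4}\sqrt x$ and $\vartheta=\zeta_{\eta/4}x^{-1/2}$, so that $u_l=\vartheta g_l$.

Step 1: the gain. With $y=x+\xi_1$ and $z=x+\xi_2$, the smallest of the four energies is $\mu=x+\min\{\xi_1,0\}+\min\{\xi_2,0\}$. For $x\ge\eta/2$, the function \eqref{eq:T} equals
\begin{gather*}
 Q(x)=\iint m(x,\xi)\,g_1(x+\xi_1)g_2(x+\xi_2)g_3(x+\xi_1+\xi_2)\,d\xi_1d\xi_2,\\
 m(x,\xi)=\phi(\mu)\,\vartheta(x+\xi_1)\vartheta(x+\xi_2)\vartheta(x+\xi_1+\xi_2).
\end{gather*}
This formula defines $Q$ on all of $\R$. Since $\mu\le x+\xi_1$, every $\partial_x^km$ is bounded and Lipschitz on $\R^3$, with constants $\lesssim1$.

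Let $Q_{\mathbf j}$ be obtained by replacing each $g_l$ by $P_{j_l}g_l$. Put $J=\max_l j_l$, $j=\min_l j_l$ and $\alpha_{\mathbf j}=2^{-s(j_1+j_2+j_3)}$. The map from $(x,\xi)$ to the three arguments preserves Lebesgue measure, so $\|Q_{\mathbf j}\|_{L^1}\lesssim\alpha_{\mathbf j}$. Differentiate $k$ times under the integral. For one further derivative we may replace $\partial_x$ by
\[
 \partial_x-\partial_{\xi_2},\qquad\partial_x-\partial_{\xi_1},\qquad\text{or}\qquad\partial_x-\partial_{\xi_1}-\partial_{\xi_2}.
\]
Apart from $m$, these fields differentiate only the first, only the second, and only the third factor, respectively. Choosing the factor of lowest frequency gives $\|\partial_x^{k+1}Q_{\mathbf j}\|_{L^1}\lesssim2^{kJ+j}\alpha_{\mathbf j}$ for each $k\ge0$. Hence
\[
 \|P_iQ_{\mathbf j}\|_{L^1}\lesssim\alpha_{\mathbf j}\min\{1,2^{j-i}\}\min\{1,2^{k(J-i)}\}\le\alpha_{\mathbf j}2^{\sigma(j-i)}\min\{1,2^{k(J-i)}\}.
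\]
Take $k>s$ and sum over $\mathbf j$. As $\sigma<s$, we obtain $\|P_iQ\|_{L^1}\lesssim2^{-i(s+\sigma)}$.

Step 2: the rates. Both kernels in \eqref{eq:A} equal $\mu_+^{1/2}$, where now $\mu=\min\{x,y,z,e\}$ and $e$ is $y+z-x$ or $x+z-y$. Write $\mu_+^{1/2}=\phi_0(\mu)+\phi(\mu)$. The function $\phi_0$ has bounded variation and is supported in $[0,\eta/2]$. For $x,y,z\ge\eta/2$ we have $\phi_0(\mu)=\phi_0(e)$. Up to reflections, this part is the convolution of $\phi_0$, $u_1$ and $u_2$, and is therefore a rate.

It remains to treat $A(x)=\iint\phi(\mu)u_1(y)u_2(z)\,dy\,dz$. Since $\mu\le y$, we have $\|A\|_\infty\lesssim1$. Let $A_{\mathbf j}$ be obtained by replacing $u_l$ by $\widetilde u_l=\vartheta P_{j_l}g_l$. Translating $x,y,z$ by the same amount translates $\mu$ by that amount. Consequently $\partial_x^kA_{\mathbf j}$ is a finite sum of terms
\[
 \iint\phi^{(k_0)}(\mu)\,\widetilde u_1^{(k_1)}(y)\,\widetilde u_2^{(k_2)}(z)\,dy\,dz,\qquad k_0+k_1+k_2=k.
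\]
For fixed $y,z$, the function $\mu$ is concave in $x$ and at most $y$. The total variation of $\phi^{(k_0)}(\mu)$ in $x$ is thus at most $2\int_0^y|\phi^{(k_0+1)}|\lesssim\sqrt y$, and the factor $\sqrt y$ is absorbed by $\vartheta$ and its derivatives. It follows that
\[
 \|\partial_x^{k+1}A_{\mathbf j}\|_{L^1}\lesssim2^{k\max\{j_1,j_2\}}2^{-s(j_1+j_2)},\qquad k\ge0.
\]
Summing as in Step 1 gives $\|P_iA'\|_{L^1}\lesssim2^{-is}$.
\end{proof}

\begin{proposition}[The localized equation]\label{prop:local}
Assume $(H_s)$, and let $0<r\le1$ and $0<\eta\le r/16$. Put $g=\zeta_rF$, $\widetilde g=\zeta_{r/4}F$ and $\vartheta_r=\zeta_{r/4}x^{-1/2}$. For every $t\in I$, in the sense of tempered distributions,
\begin{equation}\label{eq:local}
 \partial_tg=\int\zeta_r\,\Delta_h(\vartheta_r\widetilde g)\,d\Pi^\flat-Lg+\Gamma,
\end{equation}
where $0\le\Pi^\flat\le\one_{\{b\le2\eta\}}\Pi$, $\Gamma$ is a source, $[L]_s\lesssim1$, and $L\ge\frac12\beta M\sqrt r$ on $\R$.
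\end{proposition}

\begin{proof}
By $(H_s)$, $F$ has the form \eqref{eq:ansatz}. Decompose $F=F^0+F^1+F^\sharp$, where
\[
 F^0=(1-\zeta_{\eta/2})F,\qquad F^1=(\zeta_{\eta/2}-\zeta_\eta)F,\qquad F^\sharp=\zeta_\eta F.
\]
These nonnegative measures are supported in $[0,\eta]$, $[\eta/2,2\eta]$ and $[\eta,\infty)$. Put $F^\flat=F^0+F^1$ and $u=\zeta_\eta f$. By $(H_s)$ and \eqref{eq:prod}, $\|F^1\|_s+\|F^\sharp\|_s+\|u\|_s\lesssim1$.

Step 1: the cubic term. Let $\varphi\in C_b^2(\R)$ vanish on $(-\infty,r]$, and let $\cT$ be the symmetric trilinear form with kernel $\mathcal K^{\rm sym}$. Then
\[
 \cT(F,F,F)=\cT(F^\flat,F^\flat,F^\flat)+3\cT(F^\flat,F^\flat,F^\sharp)+3\cT(F^0,F^\sharp,F^\sharp)+\cT(3F^1+F^\sharp,F^\sharp,F^\sharp).
\]
The first term vanishes, because it involves only energies at most $4\eta<r$. In the second, only jumps of the third particle from an energy at least $r-2\eta$ contribute, and for these $k_{a,b}=1$. By \eqref{eq:sym2}, this term equals
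\[
 \iint\vartheta_r\widetilde g\,\Delta_h\varphi\,dx\,d\Pi^\flat,\qquad\Pi^\flat=2b^{-1/2}\one_{\{a<b\}}F^\flat(da)F^\flat(db).
\]
In the third term, the energy $a$ drawn from $F^0$ is the smallest of the three. Hence \eqref{eq:sym}, together with its limit as $a\downarrow0$, shows that this term is
\[
 \int F^0(da)\int\varphi(x)\bigl[(u*u)(x+a)+2(u*\check u)(x-a)-4f(x)(\Theta_a*u)(x)\bigr]dx,
\]
where $\Theta_a=\Theta(\cdot/a)$ and $\Theta_0=\one_{(0,\infty)}$. Uniformly in $a$, the first two convolutions are sources and the last is a nonnegative rate.

In the fourth term, all three measures coincide with $f\sqrt x\,dx$ on $[r,\infty)$. By \eqref{eq:sym} and \eqref{eq:kappa}, the gain is a combination of functions \eqref{eq:T}. The loss is $f$ times a combination of functions \eqref{eq:A}, and this combination is nonnegative because $\kappa\ge0$. By Lemma~\ref{lem:regular}, the last two terms together equal $\int\varphi(\Gamma_0-Af)\,dx$, where $\Gamma_0$ is a source and $A$ is a rate with $A\ge0$ on $[r/2,\infty)$.

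Step 2: the quadratic term. On $[r,\infty)$, pairs drawn from $F^\flat$ do not contribute to $G$. Pairs drawn from $F^0$ and $F^\sharp$ contribute $2\int V_a*u\,F^0(da)$, where
\[
 V_a(\xi)=\min\{1,(1-\xi/a)_+^{1/2}\},\qquad V_0=\one_{(-\infty,0)}.
\]
The remaining pairs give a function of the form \eqref{eq:A}. Thus $\zeta_rG$ is a rate. Since $\int G\le C$, it is a source.

Let $k$ be the largest integer smaller than $s$. By $(H_s)$, the norm of $F$ in $W^{k,1}(r/2,\infty)$ is $\lesssim1$. The function $V(x)=\int(x-y)_+F(dy)$ satisfies $0\le V\le Mx$, $0\le V'\le M$ and $V''=F$. Hence \eqref{eq:nu} gives
\[
 \|(\zeta_{r/2}\nu)'\|_\infty+\|(\zeta_{r/2}\nu)''\|_{W^{k+2,1}}\lesssim1.
\]
As $k+2>s$, it follows that $[\zeta_{r/2}\nu]_s\lesssim1$.

Step 3: conclusion. Taking $\varphi$ to be $\zeta_r$ times a Schwartz function gives \eqref{eq:local} with
\[
 \Gamma=\zeta_r(\Gamma_0+\beta G),\qquad L=\zeta_{r/2}\bigl(x^{-1/2}A+\beta\nu\bigr)+(1-\zeta_{r/2})M.
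\]
The last summand vanishes on the support of $g$. The bounds on $\Gamma$ and $L$ follow from the first two steps, \eqref{eq:prod} and \eqref{eq:nu}.
\end{proof}

\subsection{The regularity bootstrap}

\begin{proposition}[Gain of regularity]\label{prop:boot}
Assume \textnormal{(IC1)}, \textnormal{(IC2)}, and $(H_s)$ for some $0<s<s_*$. Then $(H_{s'})$ holds for $s'=\min\{s+\sigma/2,s_*\}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:local} and \eqref{eq:comm1}, there is $N_1\ge1$ such that
\begin{equation}\label{eq:N1}
 \|P_j\Gamma\|_{L^1}+\|[P_j,L]g\|_{L^1}\le C\eta^{-N_1}2^{-j(s+\sigma)}.
\end{equation}
Suppose that $(H_\tau)$ holds for some $\tau\in[s,s')$. Since $\zeta_r\widetilde g=g$,
\[
 P_j\bigl(\zeta_r\Delta_h(\vartheta_r\widetilde g)\bigr)=\Delta_h(\vartheta_rP_jg)+\Delta_h[P_j,\vartheta_r]g+P_je_h,
\]
where $e_h=\sum_\pm\bigl(\zeta_r-\zeta_r(\cdot\pm h)\bigr)(\vartheta_r\widetilde g)(\cdot\pm h)$. The first term is dissipative:
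\[
 \int\operatorname{sgn}(P_jg)\,\Delta_h(\vartheta_rP_jg)\,dx\le\int\Delta_h(\vartheta_r|P_jg|)\,dx=0.
\]
Apply \eqref{eq:comm2} and \eqref{eq:prod} with the index $\tau$. They bound the $L^1$ norms of the other two terms by $Chr^{-N}2^{-j\tau}$, with $C$ and $N$ independent of $\eta$.

Now apply $P_j$ to \eqref{eq:local}, multiply by $\operatorname{sgn}(P_jg)$, and use \eqref{eq:rates} and \eqref{eq:N1}. In the time-integrated sense,
\[
 \frac d{dt}\|P_jg\|_{L^1}+\tfrac12\beta M\sqrt r\,\|P_jg\|_{L^1}\le C\sqrt\eta\,r^{-N}2^{-j\tau}+C\eta^{-N_1}2^{-j(s+\sigma)}.
\]
The left-hand side does not depend on $\eta$, so we may choose $\eta=\frac r{16}2^{-j\sigma/(2N_1)}$. Then (IC2) and \eqref{eq:average}, with $\delta=r/4$, give $(H_{\tau'})$ for
\[
 \tau'=\min\Bigl\{\tau+\frac\sigma{4N_1},\,s'\Bigr\}.
\]
The number $N_1$ was fixed by $(H_s)$ and does not depend on $\tau$. Starting from $\tau=s$, we therefore reach $s'$ in finitely many steps.
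\end{proof}

\section{Classical formulation and long-time behavior}\label{sec:classical}

\subsection{The normal-fluid equation}

\begin{proposition}[Pointwise equation]\label{prop:classical}
Assume $(H_s)$ with $s>2$. Then $f\in C^1(I\times(0,\infty))$, and \eqref{eq:twofluid} holds at every point, with absolutely convergent integrals.
\end{proposition}

\begin{proof}
Step 1: regularity in time. Fix $r$, and take $\eta=r/16$ in \eqref{eq:local}. For some $\alpha\in(0,1)$, the functions $g$, $\widetilde g$ and $\Gamma$ are bounded in $C^{1,\alpha}$, uniformly in $t$. Hence $\Delta_h(\vartheta_r\widetilde g)=O(h)$ in $C^\alpha$. The function $L$ is Lipschitz and locally bounded, also uniformly in $t$. Thus $\partial_tg$ is bounded in $C^\alpha$ on compact sets. By Definition~\ref{def:weak}, $g$ and $\partial_tg$ are continuous in $t$ as distributions. The Arzel\`a--Ascoli theorem shows that $g$, $\partial_xg$ and $\partial_tg$ are jointly continuous.

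Step 2: absolute convergence. Fix $t$, and let $x$ range over a compact subset of $(0,\infty)$. On $[x/2,\infty)$, the function $f$ is bounded, Lipschitz and integrable. In $\mathcal C_4$ we may assume $z\le y$, so that $y\ge x/2$. The cubic part of the bracket is
\[
 f(z)f(x_*)\bigl(f(y)-f(x)\bigr)+f(x)f(y)\bigl(f(z)-f(x_*)\bigr).
\]
Since $y-x=x_*-z$,
\[
 W|f(y)-f(x)|\le C\sqrt{\min\{z,x_*\}}\,\min\{1,|z-x_*|\}\le C\sqrt{zx_*}.
\]
The integral of the first product is therefore at most $CM^2$. For the second product and the quadratic terms, use $W\le\min\{\sqrt z,\sqrt{x_*}\}$ and the finiteness of mass and energy. In $\mathcal C_3$, reduce the first integral to $y\le x/2$ by symmetry, and use $f(y)|f(x\pm y)-f(x)|\le C\sqrt yf(y)$.

Step 3: identification. Put $f_\eps=\zeta_\eps f$. The bounds of Step 2 show that $\mathcal C_l(f_\eps)\to\mathcal C_l(f)$ locally uniformly on $(0,\infty)$ as $\eps\downarrow0$, for $l=3,4$. Each term of $\mathcal C_l(f_\eps)$ converges separately and is continuous in $x$.

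Evaluate the right-hand side of \eqref{eq:weak} at $f_\eps\sqrt x\,dx+n\delta_0$, with $\varphi\in C_c^2(0,\infty)$. By the symmetry of $W$ in the four energies, the terms without $n$ equal $\int\varphi\,\mathcal C_4(f_\eps)\sqrt x\,dx$. By Lemma~\ref{lem:jump}, the terms with $n^2$ or $n^3$ vanish, and the coefficient of $n$ is the integral of $\varphi$ against
\[
 f_\eps*f_\eps+2f_\eps*\check f_\eps-4f_\eps\int_0^xf_\eps+\beta\Bigl(2\int_x^\infty f_\eps-xf_\eps\Bigr)=\sqrt x\,\mathcal C_3(f_\eps).
\]
Letting $\eps\downarrow0$ gives \eqref{eq:twofluid} in the sense of distributions in $x$. Both sides are continuous in $x$, so the identity holds everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Proposition~\ref{prop:sing}, divide by $R$ and let $R\downarrow0$ to obtain the first assertion of \eqref{eq:main-sing}. Letting $R\to\infty$ instead gives the second.

Under (IC2), Proposition~\ref{prop:first} gives $(H_{s_0})$. Each application of Proposition~\ref{prop:boot} either reaches $s_*$ or raises the index by at least $\frac14\min\{s_0,1\}$. This proves \eqref{eq:main-besov}. The assertions for $s_*>2$ follow from Proposition~\ref{prop:classical} and conservation of mass. Finally, under (IC3), apply \eqref{eq:main-besov} with $s_*>k+1$ and $r=\frac14\min\{x,1\}$. The embedding $B^{s_*}_{1,\infty}(\R)\subset C_b^k(\R)$ yields \eqref{eq:main-smooth}.
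\end{proof}

\subsection{Convergence of all derivatives}
Let $\beta=1$ and $E>0$. Denote by $F_{\rm be}$ the Bose--Einstein equilibrium with mass $M$ and energy $E$. It has the form \eqref{eq:ansatz}, with density $f_{\rm be}(x)=(Ae^{x/\kappa}-1)^{-1}$ for some $A\ge1$ and $\kappa>0$. Cai and Lu \cite[Theorem 1.4]{CL} proved that, for every such datum $F_0$ and every $\lambda\in(1/20,1/19)$, there is a conservative weak solution with
\begin{equation}\label{eq:CL}
 \int(1+x)\,d|F_t-F_{\rm be}|\le C(1+t)^{-\lambda/8},\qquad t\ge0.
\end{equation}

\begin{corollary}[Smooth convergence at every temperature]
Let $\beta=1$ and $E>0$, and assume \textnormal{(IC1)} and \textnormal{(IC3)}. Every conservative weak solution satisfying \eqref{eq:CL} obeys
\[
 \sup_{x\ge r}\bigl|\partial_x^k\bigl(f(t,x)-f_{\rm be}(x)\bigr)\bigr|\le C_{k,r}(1+t)^{-1/160},\qquad t\ge0,\quad k\ge0,\quad0<r\le1.
\]
\end{corollary}

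\begin{proof}
Put $v=\zeta_{r/4}(F_t-F_{\rm be})$. Since $\zeta_{r/4}F_{\rm be}$ is a Schwartz function, \eqref{eq:main-besov} bounds $\|v\|_s$ uniformly in $t$, for every $s$. For $s>k+1$, interpolation gives
\[
 \|v\|_{C_b^k}\le C\|v\|_{W^{k+1,1}}\le C\|v\|_{L^1}^{1-(k+1)/s}\|v\|_s^{(k+1)/s}.
\]
As $\lambda/8>1/160$, the claim follows from \eqref{eq:CL} when $s$ is large.
\end{proof}

\end{document}
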